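\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,mathrsfs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\bV}{\mathbb V}
\newcommand{\co}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
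\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fX}{\mathfrak X}
\newcommand{\sM}{\mathsf M}
\newcommand{\hS}{\widehat S}
\newcommand{\an}{\mathrm{an}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\rI}{\mathrm I}
\newcommand{\rU}{\mathrm U}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Fil}{Fil}

\begin{document}
\title{Adjunction with poles on eigenvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ding showed that, near a critical classical point of the eigencurve, the Jacquet--Emerton functor is adjoint to parabolic induction once an explicit pole is allowed. We prove such an adjunction for all quasi-split groups, around every point of the eigenvariety. For definite unitary groups of any rank, under the Taylor--Wiles hypotheses, we determine the pole at all generic points, of arbitrary weight. It is the ideal of congruences between the point and its companion points of lower weight. We also show that the two-variable $p$-adic $L$-functions of Ding and of Bella\"iche agree up to a unit.
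\end{abstract}

\tableofcontents

\section{Introduction}
Let $G$ be a quasi-split $p$-adic reductive group, and let $\Pi$ be an admissible Banach representation of $G$ which is injective over compact open subgroups. The main examples come from the completed cohomology of modular curves and of definite unitary groups. The Jacquet--Emerton module $J_B(\Pi^{\an})$ is dual to the sections of a coherent sheaf $\cM$ on the eigenvariety $\cE$. A small open $\cU\subset\cE$ therefore gives a map $j:\cM(\cU)^\vee_b\to J_B(\Pi^{\an})$. One would like $j$ to come from a morphism of $G$-representations
\begin{equation}\label{want}
\big(\Ind_{\overline B}^G\cM(\cU)^\vee_b\otimes\delta_B^{-1}\big)^{\an}\longrightarrow\Pi^{\an}.
\end{equation}

For modular curves, Emerton proved this away from the points that have a companion, and used it to construct two-variable $p$-adic $L$-functions \cite[\S4.5]{Em}. At the other points $j$ must be replaced by $j\circ\gamma$ for a suitable $\gamma\in\co(\cU)$. We call the ideal $\cI$ of such $\gamma$ the \emph{pole ideal}. Ding characterized $\cI$ in terms of classical vectors \cite[Thm.~3.2]{Ding}. At a critical refinement of a newform he showed that $\cI=(r^{e-1})$, where $r$ is a uniformizer and $e$ is the ramification index over weight space \cite[Thm.~4.2]{Ding}. His computation uses the smoothness of the eigencurve and the local freeness of $\cM$. Both fail at critical points in higher rank \cite{BHS3,HHS}, where the adjunction formulas of \cite{Br,BC} treat one character at a time.

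We first prove an adjunction for every $G$ and around every point of $\cE$ (Theorem \ref{adj}). We construct a coherent sheaf $\cN\supset\cM$, whose sections have at most simple poles along a locally finite set of root hyperplanes, such that
\[
\Hom_{G,\cH}\Big(\big(\Ind_{\overline B}^G\cF(\cU)^\vee_b\otimes\delta_B^{-1}\big)^{\an},\Pi^{\an}\Big)\cong\Hom(\cN|_{\cU},\cF)
\]
for all coherent sheaves $\cF$ that are torsion-free over weight space. Here $\cH$ is the Hecke algebra. In particular $\cI=\Ann(\cN/\cM)$.

Our main result (Theorem \ref{main}) computes $\cN$ and $\cI$ for definite unitary groups in $n$ variables, under the Taylor--Wiles hypotheses. At every generic point $z$,
\begin{itemize}
\item $\cN$ is free over $\co_{\cE}$, and $\cM=\cI\cN$;
\item $\cI$ is the ideal of congruences between $z$ and its companion points of lower weight;
\item $\cI$ is isomorphic to the canonical module of $\cE$.
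\end{itemize}
The point $z$ need not be smooth, classical or de Rham, and its weight need not be regular or integral. We do not compute $\cI$ at non-generic points or without the Taylor--Wiles hypotheses.

Finally we return to modular curves. We recover Ding's theorem, and show that his two-variable $p$-adic $L$-function is a unit multiple of that of Bella\"iche \cite{Bel} (Theorem \ref{comp}). In \cite[Prop.~4.9]{Ding} a divisibility is obtained, under a non-vanishing assumption.

The closest earlier work on the main result is that of Hellmann, Hernandez and Schraen \cite{HHS}, which is motivated by conjectures of Emerton, Gee and Hellmann \cite{EGH}. For $n=3$, at crystalline points of regular weight, they show that a patching functor on category $\co$ takes dual Verma modules to free sheaves and Verma modules to dualizing sheaves. We take from them the use of this functor on Soergel's deformed category $\co$, and of the antidominant projective. In place of their d\'evissage we use a congruence argument in the style of the numerical criterion of Wiles and Diamond \cite{Dia}. We also use the local models of Breuil, Hellmann and Schraen \cite{BHS3} and Wu \cite{Wu}, adapted to non-integral weights. Step (b) of Proposition \ref{ranks} is a form of the principle that partially classical points are partially de Rham, due to Ding and Wu (see \cite{Wu}). The relation between families of principal series and overconvergent homology, which we do not use, is studied in \cite{Tar}.

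Section \ref{s2} contains recollections. The general adjunction is proved in \S\ref{s3}, the poles for unitary groups are computed in \S\ref{s4}, and \S\ref{s5} concerns $p$-adic $L$-functions.

\subsection{Notations}
The coefficient field $E$ is finite over $\Q_p$, and is enlarged so that the points under discussion are rational. The group $G$ consists of the $\Q_p$-points of a connected quasi-split reductive group that splits over $E$. We fix opposite Borel subgroups $B=TN$ and $\overline B=T\overline N$, and write $\fg,\ft,\fn,\overline\fn$ for the Lie algebras over $E$. Let $\Phi\supset\Phi^+$ be the roots and the positive roots. Let $\varrho$ be a weight equal to $1$ on the simple coroots, and put $w\cdot\nu=w(\nu+\varrho)-\varrho$. We write $\nu\le\mu$ if $\mu-\nu$ is a sum of positive roots. A weight is \emph{integral} if it is that of an algebraic character.

Let $T_0\subset T$ be the maximal compact subgroup and $N_0\subset N$ a compact open subgroup. The monoid $T^+=\{t: tN_0t^{-1}\subset N_0\}$ acts on $N_0$-invariants by
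\[
\pi_t=[N_0:tN_0t^{-1}]^{-1}\sum_{u\in N_0/tN_0t^{-1}}ut .
\]
We put $S=\rU(\ft)$ and $\rI(U)=(\Ind_{\overline B}^GU\otimes\delta_B^{-1})^{\an}$, where $\delta_B$ is the modulus character. The strong dual is denoted by $(-)^\vee_b$.

\section{Eigenvarieties and Verma modules}\label{s2}
\subsection{Eigenvarieties}\label{s21}
Let $\Pi$ be a Banach representation of $G$ such that
\begin{equation}\label{inj}
\Pi|_{G_0}\text{ is a direct summand of some }\cC(G_0,E)^{\oplus s}
\end{equation}
for one, and hence every, compact open subgroup $G_0$. Let $\cH$ be a commutative algebra acting on $\Pi$ by continuous $G$-endomorphisms, and put $V=\Pi^{\an}$.

The dual of $J_B(V)$ is the space of sections of a coherent sheaf $\cM$ on the character space $\widehat T$. The eigenvariety $\cE$ is the relative spectrum of the algebra of endomorphisms of $\cM$ generated by $\cH$ \cite[\S2.3]{Em}. We write its points as $z=(x,\chi)$, with $x$ an eigensystem of $\cH$ and $\chi\in\widehat T$. The canonical lifting $J_B(V)\to V^{N_0}$ identifies the generalized $z$-eigenspaces of the two sides, and their dual is the completed stalk $\widehat\cM_z$.

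By \eqref{inj}, $\cE$ is admissibly covered by affinoids $\cU_0$ that are finite over affinoid opens $\cV_0\subset\widehat T_0$, with $\cM(\cU_0)$ finite projective over $\co(\cV_0)$ (see \cite[Prop.~4.2.36]{EmI} and the proof of \cite[Prop.~3.11]{BHS1}). The elements of $S$ are functions on $\widehat T_0$, through the \'etale map $\chi\mapsto d\chi$. The identity component of $\widehat T_0$ is the open unit polydisc. We call $\cU\subset\cE$ \emph{small} if it is the inverse image in some $\cU_0$ of a coset $\cV\subset\cV_0$ of the open polydisc of some radius $<1$. Every point has a basis of small neighborhoods.

\subsection{Verma modules}
Let $\Delta=\rU(\fg)/\rU(\fg)\fn\cong\rU(\overline\fn)\otimes S$ be the universal Verma module, with $S$ acting on the right. Let $\nabla$ be the universal dual Verma module. It is the space of $S$-valued polynomial functions on $N$, with the $\fg$-action of the principal series. Sending $1$ to $1$ defines a map $\theta:\Delta\to\nabla$.

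For $\alpha\in\Phi^+$ and $k\ge1$ put $h_{\alpha,k}=\alpha^\vee+\langle\varrho,\alpha^\vee\rangle-k\in S$. We use two results of Shapovalov \cite[\S4.12, \S5.8]{Hum}.
\begin{itemize}
\item In degree $-\eta$, the determinant of $\theta$ is $\prod_{\alpha,k}h_{\alpha,k}^{\mathsf p(\eta-k\alpha)}$ up to $E^\times$, where $\mathsf p$ is Kostant's partition function.
\item There is $\Theta_{\alpha,k}\in\Delta$ of degree $-k\alpha$, non-zero modulo every maximal ideal of $S$, with $\fn\Theta_{\alpha,k}\subset\Delta h_{\alpha,k}$. For $\alpha$ simple we take $\Theta_{\alpha,k}=X_{-\alpha}^k$, a power of a root vector.
\end{itemize}
In particular $\Delta\subset\nabla\subset\Delta\otimes_S\Frac S$.

\begin{lemma}\label{shap}
Let $\fq\subset S$ be a prime of height at most one. If $\fq=(h_{\alpha,k})$, then
\[
\nabla_\fq=\Delta_\fq+(\rU(\fg)\Theta_{\alpha,k})_\fq\,h_{\alpha,k}^{-1}.
\]
If $\fq$ is not of this form, then $\nabla_\fq=\Delta_\fq$.
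\end{lemma}
\begin{proof}
The second case follows from the determinant formula. In the first case, the $\fn$-invariants of $\nabla/h_{\alpha,k}$ are the constants, so $\Theta_{\alpha,k}\in\nabla h_{\alpha,k}$. This gives the inclusion $\supset$. As $\rU(\overline\fn)\otimes k(\fq)$ is a domain, the right side has length $\mathsf p(\eta-k\alpha)$ modulo $\Delta_\fq$ in degree $-\eta$. So does the left side, by the determinant formula.
\end{proof}

\section{Adjunctions}\label{s3}
For $\ell\in V^\vee$ and $y\in\Delta$, let $[\ell,y]\in\cM(\cE)$ be the functional $v\mapsto\ell(yv)$ on $J_B(V)$, where $v$ is lifted to $V^{N_0}$. It is $S$-linear in $y$. Hence it is defined for all $y\in\nabla$, as a section of $\cM\otimes_S\Frac S$. We put
\[
\cN=\sum_{\ell\in V^\vee,\ y\in\nabla}\co_\cE\,[\ell,y],\qquad \cI=\Ann(\cN/\cM).
\]
The sections $[\ell,1]$ separate eigenvectors, so they generate $\cM$. Thus $\cM\subset\cN$.

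\begin{lemma}\label{theta}
Let $v\in V^{N_0}$ be a generalized $(x,\chi)$-eigenvector killed by $h_{\alpha,k}$. Then $\Theta_{\alpha,k}v$ lies in the generalized $(x,\chi\alpha^{-k})$-eigenspace of $V^{N_0}$. If $(x,\chi)$ ranges over an affinoid of $\cE$, then this space is zero for all $k$ beyond a uniform bound.
\end{lemma}
\begin{proof}
The space of vectors killed by $\fn$ and $h_{\alpha,k}$ is $B$-stable. On this space $\Theta_{\alpha,k}$ commutes with $N$, because $\fn\Theta_{\alpha,k}\subset\Delta h_{\alpha,k}$. Hence $\Theta_{\alpha,k}v\in V^{N_0}$ and $\pi_t\Theta_{\alpha,k}v=\alpha(t)^{-k}\Theta_{\alpha,k}\pi_tv$.

Choose $t\in T^+$ with $|\alpha(t)|<1$ for all $\alpha\in\Phi^+$. The operator $\pi_t$ is bounded on $\Pi^{N_0}$, and $|\chi(t)|$ is bounded below on an affinoid. So $\chi(t)\alpha(t)^{-k}$ is not an eigenvalue for large $k$.
\end{proof}

\begin{proposition}
Let $\cU_0$ be as in \S\ref{s21}. Let $g$ be the product of the finitely many $h_{\alpha,k}$ that vanish at a point $(x,\chi)\in\cU_0$ with $(x,\chi\alpha^{-k})\in\cE$. Then $g\cN\subset\cM$ on $\cU_0$. In particular $\cN$ is coherent.
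\end{proposition}
\begin{proof}
Suppose that $h_{\alpha,k}$ is not a factor of $g$, and let $u\in\rU(\fg)$. By Lemma \ref{theta}, the section $[\ell,u\Theta_{\alpha,k}]=[\ell\circ u,\Theta_{\alpha,k}]$ vanishes in every completed stalk of $\cM/h_{\alpha,k}$ on $\cU_0$. So it is divisible by $h_{\alpha,k}$. By Lemma \ref{shap}, $g[\ell,y]$ is therefore integral at every height one prime of $\co(\cV_0)$, for all $y\in\nabla$. This ring is normal and $\cM(\cU_0)$ is projective over it. Hence $g[\ell,y]\in\cM(\cU_0)$.
\end{proof}

\begin{theorem}\label{adj}
Let $\cU\subset\cE$ be small, and let $\cF$ be a coherent sheaf on $\cU$ without $S$-torsion. Then the Jacquet--Emerton functor induces a bijection
\[
\Hom_{G,\cH}\big(\rI(\cF(\cU)^\vee_b),V\big)\xrightarrow{\ \sim\ }\Hom(\cN|_\cU,\cF)\subset\Hom(\cM|_\cU,\cF).
\]
Moreover:
\begin{enumerate}
\item[(1)] for $\gamma\in\co(\cU)$, the map $j\circ\gamma$ comes from a morphism \eqref{want} if and only if $\gamma\in\cI(\cU)$;
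\item[(2)] the morphism $\iota:\rI(\cN(\cU)^\vee_b)\to V$ attached to the identity of $\cN$ is non-zero on $\rI(Ev)\cong\rI(\chi)$, for every $z=(x,\chi)\in\cU$ and every non-zero $v\in(z^*\cN)^\vee$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $U=\cF(\cU)^\vee_b$. It is of compact type, and is a union of $T$-stable Banach spaces. We apply \cite[Thm.~0.13]{EmII}, which says the following. If $U$ is allowable, then the $G$-maps to $V$ from the closed subrepresentation of $\rI(U)$ generated by $1_{N_0}\otimes U$ correspond bijectively to the balanced $T$-maps $U\to J_B(V)$. Here \emph{allowable} means that continuous equivariant maps $U\otimes W_1\to U\otimes W_2$ are strict, for all algebraic representations $W_i$ of $T$. \emph{Balanced} means that the induced map $\Delta\otimes_SU\to V$ kills the kernel of $\theta\otimes1:\Delta\otimes_SU\to\nabla\otimes_SU$.

Step (a). We show that $U$ is allowable. The dual of $U\otimes W_i$ is the space of sections of a coherent sheaf on a finite union $\cV'$ of translates of $\cV$. Two translates are equal or disjoint, so $\cV'$ is an increasing union of Weierstrass domains in $\widehat T_0$. Hence $E[T_0]$ has dense image in $\co(\cV')$. The transpose of a continuous equivariant map is thus a morphism of coherent sheaves on the Stein space $\cV'$, and so is strict.

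Step (b). In each degree $\eta$, the transpose of $\theta\otimes1$ is the restriction map
\begin{equation}\label{res}
\Hom_S(\nabla_\eta,\cF(\cU))\longrightarrow\Hom_S(\Delta_\eta,\cF(\cU)).
\end{equation}
It is injective because $\cF$ is torsion-free, and it has closed image by coherence. So $\theta\otimes1$ is surjective. The closed subrepresentation generated by $1_{N_0}\otimes U$ therefore contains all locally polynomial functions with compact support in $N$. These are dense in $\cC^{\la}_c(N,U)$, whose translates span $\rI(U)$. So this subrepresentation is all of $\rI(U)$.

Step (c). The continuous $T\times\cH$-maps $U\to J_B(V)$ are the transposes of the morphisms $\gamma:\cM|_\cU\to\cF$. The image of \eqref{res} is closed, so it is the annihilator of the kernel of $\theta\otimes1$. Hence $\gamma$ is balanced if and only if the map $y\mapsto\gamma[\ell,y]$ lies in this image for all $\ell$ and $\eta$. This says that $\gamma[\ell,y]\in\cF(\cU)$ for all $y\in\nabla$, that is, that $\gamma$ extends to $\cN$. We obtain the bijection, and (1) is the case $\cF=\cM$.

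For (2), we have $\ell(\iota(1_{N_0}y\otimes v))=v([\ell,y])$ for all $v\in\cN(\cU)^\vee_b$ and $y\in\Delta$. By the surjectivity of $\theta\otimes1$, the same holds for $y\in\nabla$. Since the $[\ell,y]$ generate $\cN$, (2) follows.
\end{proof}

\section{Poles for definite unitary groups}\label{s4}
\subsection{Statement}
Let $p>2$. Let $F/F^+$ be a CM extension that is unramified at all finite places and split above $p$, with $\zeta_p\notin F$. We fix a unitary group for $F/F^+$ in $n$ variables, compact at infinity and quasi-split at all finite places. We fix a sufficiently small tame level, hyperspecial outside a finite set $\Sigma$ of split places that contains those above $p$. Let $\overline\rho$ be an absolutely irreducible residual representation, automorphic of this level, with $\overline\rho(\Gal_{F(\zeta_p)})$ adequate. These are the Taylor--Wiles hypotheses, as in \cite{BHS3,Wu}.

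We take $G=\prod_{v\mid p}\GL_n(F_v^+)$. Let $\Pi$ be the $\overline\rho$-part of the space of continuous automorphic forms, and $\cH$ the global deformation ring. A point $z=(x,\chi)$ gives local Galois representations $r_v$ for $v\in\Sigma$. Its \emph{parameter} $\delta=(\delta_{v,i})$ is defined by
\[
\chi=\delta_B\prod_{v\mid p}(\delta_{v,1}\otimes\delta_{v,2}\varepsilon\otimes\cdots\otimes\delta_{v,n}\varepsilon^{n-1}),
\]
where $\varepsilon$ is the cyclotomic character. With $\varrho=(0,-1,\dots,1-n)$ we have $d\delta=d\chi+\varrho$. We call $z$ \emph{generic} if
\begin{enumerate}
\item[(i)] for $v\mid p$ and $i\ne j$, neither $\delta_{v,i}/\delta_{v,j}$ nor $\varepsilon\delta_{v,i}/\delta_{v,j}$ is algebraic;
\item[(ii)] for the other $v\in\Sigma$, we have $\Hom(r_v,r_v(1))=0$.
\end{enumerate}

Put $\mu=d\chi$ and $\Phi_z=\{\alpha\in\Phi:\langle\mu,\alpha^\vee\rangle\in\Z\}$. Let $\Omega$ be the dot orbit of $\mu$ under the Weyl group of $\Phi_z$, and let $\lambda$ be its largest element. For $\nu\in\mu+\Z\Phi$, let $\chi_\nu$ be the product of $\chi$ with the algebraic character $\nu-\mu$, and put $z_\nu=(x,\chi_\nu)$. The $z_\nu\in\cE$ with $\nu\in\Omega$ are the \emph{companion points} of $z$.

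Let $\widehat R$ be the completed local ring of $(\operatorname{Spf}\cH)^{\rm rig}\times\widehat T$ at $z$. By translation in $\widehat T$, we write $\widehat\co_{\cE,z_\nu}=\widehat R/J_\nu$. We put $J_\nu=\widehat R$ if $z_\nu\notin\cE$.

\begin{theorem}\label{main}
Let $z\in\cE$ be a generic point, of any weight $\mu$.
\begin{enumerate}
\item[(1)] Near $z$, the sheaf $\cN$ is free over $\co_\cE$, and $\cM=\cI\cN$.
\item[(2)] The ideal $\widehat\cI_z$ is the image of $\bigcap_{\nu\in\Omega,\,\nu<\mu}J_\nu$ in $\widehat\co_{\cE,z}$. It is isomorphic to the canonical module of $\widehat\co_{\cE,z}$.
\item[(3)] The rank $m$ of $\cN$ is the same at all companion points of $z$.
\end{enumerate}
\end{theorem}
Together with Theorem \ref{adj}, this gives a universal morphism $\rI(\co(\cU)^\vee_b)^{\oplus m}\to V$ on a neighborhood $\cU$ of $z$, whose $m$ components stay linearly independent at every point of $\cU$. The ideal $\cI$ need not be principal: in the examples of \cite{HHS} with $n=3$, the sheaf $\cM$ is not free.

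The proof takes the rest of this section. We use the following properties of patching (see \cite{CEG} and \cite[\S3]{BHS1}).
\begin{itemize}
\item[(P1)] There are a power series ring $S_\infty$ over $\co_E$, an $S_\infty$-algebra $R_\infty$, and a Banach representation $\Pi_\infty$ of $G$ with an action of $R_\infty$. The dual of $\Pi_\infty$ is finite projective over $S_\infty[[G_0]][1/p]$. The part of $\Pi_\infty$ killed by the augmentation ideal of $S_\infty$ is $\Pi$, compatibly with a surjection $R_\infty\to\cH$. The generic fiber $\fX_\infty$ of $R_\infty$ is the product of a polydisc and of the reduced framed deformation spaces at the $v\in\Sigma$.
\item[(P2)] Let $V_\infty\subset\Pi_\infty$ be the space of locally $R_\infty$-analytic vectors. Its Jacquet--Emerton module defines a sheaf $\cM_\infty$, with reduced support $\cE_\infty\subset\fX_\infty\times\widehat T$. Let $\fX_{\rm tri}$ be the reduced subspace where $(r_v,\delta_v)$ lies on the trianguline variety for all $v\mid p$. Then $\cE_\infty$ is a union of irreducible components of $\fX_{\rm tri}$. It is finite over a Fredholm hypersurface over $\cW_\infty=(\operatorname{Spf}S_\infty)^{\rm rig}\times\widehat T_0$, and $\cM_\infty$ is locally finite projective over $\cW_\infty$, as in \S\ref{s21}.
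\item[(P3)] If the eigenspace of $y\in\fX_\infty$ in $\Pi_\infty$ contains a non-zero locally algebraic vector, then $y$ is de Rham at all $v\mid p$. Indeed, for a fixed weight and level at $p$, the modules being patched are modules over potentially semistable deformation rings (see the proof of \cite[Lem.~4.17]{CEG}).
\end{itemize}
The sections $[\ell,y]$ and Lemma \ref{theta} carry over to $V_\infty$ without change.

Until \S\ref{s45}, $z$ is any generic point of $\cE_\infty$. Let $\widehat R_\infty$ be the completed local ring of $\fX_\infty\times\widehat T$ at $z$. Let $\Lambda$ be that of $\cW_\infty$ at the image of $z$, and let $\fa\subset S_\infty[1/p]$ be the maximal ideal below $z$. We identify the completion $\hS$ of $S$ at $0$ with the completed local ring of $\widehat T_0$ at any $\chi_\nu$, by $h\mapsto h-\nu(h)$. Thus $\Lambda/\fa=\hS$. For $\nu\in\Omega$ we put
\[
c_\nu=\prod_{\alpha\in\Phi_z^+,\ \langle\nu+\varrho,\alpha^\vee\rangle<0}\alpha^\vee\ \in\hS .
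\]

\subsection{Local models in arbitrary weight}
For each embedding $\tau:F^+\to E$, partition $\{1,\dots,n\}$ according to the class of $\mu_{\tau,i}$ in $E/\Z$. Let $L$ be the corresponding product of general linear groups. Its root system is $\Phi_z$. Let $X$ be the scheme of triples consisting of
\begin{itemize}
\item an element $\psi$ of the Lie algebra $\fl$ of $L$;
\item in each block, a $\psi$-stable full flag;
\item in each block, a $\psi$-stable decreasing filtration, whose jumps are the numbers $-(\mu+\varrho)_{\tau,i}$ of that block, counted with multiplicity.
\end{itemize}
The filtration of a block is thus indexed by a coset of $\Z$. The eigenvalues of $\psi$ along the flags define a map $\kappa:X\to\ft^*$.

The $L$-orbits on pairs (flags, filtrations) are the $O_\nu$ for $\nu\in\Omega$. On $O_\nu$, the $i$-th graded line of the flag has jump $-(\nu+\varrho)_{\tau,i}$. At the standard point of $O_\nu$, the flags have stabilizer $\fb\subset\fl$. The stabilizer $\fl_\nu$ of the filtrations has the roots $\beta$ with $\langle\nu+\varrho,\beta^\vee\rangle\le0$. So the roots of the normal space $\fl/(\fb+\fl_\nu)$ are the $-\alpha$ with $\alpha^\vee\mid c_\nu$, $\alpha>0$.

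The inverse image $X_\nu^\circ$ of $O_\nu$ in $X$ is a vector bundle over $O_\nu$. It has dimension $\dim\fl$ and is smooth over $\ft^*$. Counting equations shows that $X$ is a local complete intersection, flat over $\ft^*$. It is generically \'etale over $\fl$, and hence reduced. Its irreducible components are the closures $X_\nu$ of the $X_\nu^\circ$. On $X_\nu$,
\begin{equation}\label{eig}
\text{the eigenvalues of $\psi$ on the graded piece of jump $-a$ are the $\kappa_{\tau,i}$ with }(\nu+\varrho)_{\tau,i}=a.
\end{equation}
Finally, $X_\nu$ is unibranch at the points where $\psi$ is nilpotent. This is proved in \cite[\S2]{Wu}, from the normality theorem of \cite{BHS3}.

\begin{proposition}\label{model}
There is a quotient $A$ of $\widehat R_\infty$, of dimension $\dim\Lambda$, with the following properties.
\begin{enumerate}
\item[(1)] After adjoining the variables that describe a choice of bases, $A$ is formally smooth over the completion of $X$ at a point $\xi$ with $\psi$ nilpotent. The map $\hS\to A$ is given by $\kappa$, up to sign.
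\item[(2)] Let $A_\nu$ be the quotient of $A$ defined by $X_\nu$. If $z_\nu\in\cE_\infty$, then $\widehat\co_{\cE_\infty,z_\nu}=A_\nu$.
\end{enumerate}
In particular $A$ is reduced, Gorenstein and flat over $\hS$. Its irreducible components are given by the non-zero $A_\nu$, and they become disjoint over $\Frac\hS$.
\end{proposition}
\begin{proof}
For integral $\mu$ this is in \cite[\S3]{BHS3} and \cite[\S3]{Wu}, whose method we follow. By (ii), the factors of $\fX_\infty$ away from $p$ are smooth at $x$. So it suffices to treat one place $v\mid p$. Put $K=F_v^+$, let $\cR$ be the Robba ring, and drop $v$ from the notation.

The module $\cD=D_{\rm rig}(r)[1/t]$ has a unique triangulation of parameter $\delta$. The framed deformations of $r$ to which this triangulation lifts are represented by a quotient $A_v$ of the deformation ring. This quotient carries a universal parameter lifting $\delta$. If $(r,\delta')$ lies on the trianguline variety and $\delta'/\delta$ is algebraic, then the completed local ring at $(r,\delta')$ is a quotient of $A_v$, compatibly with parameters. These facts are \cite[Prop.~3.4.6, 3.7.1--3.7.3]{BHS3}, whose proofs use (i) and no condition on the weights.

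Step (a). We define the map to $X$. Two $B_{\dR}$- or $B_{\dR}^+$-representations with no common Sen weight modulo $\Z$ have no non-zero morphisms or extensions. So for an artinian deformation $r'$ of $r$, each $\tau$-component of $B^+_{\dR}\otimes r'$ splits canonically according to the classes of Sen weights in $E/\Z$ \cite{Fon}. After a fixed twist, each summand is almost de Rham.

Fontaine's functor $D_{\rm pdR}$ identifies almost de Rham $B_{\dR}$-representations with free modules equipped with a nilpotent endomorphism $\psi$. It identifies stable lattices with $\psi$-stable filtrations \cite[\S\S3.1--3.2]{BHS3}. We shift the indices to undo the twist. The triangulation gives a full flag in each summand. After choosing bases we obtain a point of $X$, whose image under $\kappa$ is the variation of the weight of the parameter, up to sign.

Step (b). We show that the passage from triangulated deformations of $\cD$ to flagged $B_{\dR}$-representations is formally smooth. Let $\eta=\delta_i/\delta_j$ with $i\neq j$. By (i) and \cite[Prop.~6.2.8]{KPX}, for every $a\in\Z$ the module $t^a\cR(\eta)$ has $H^0=H^2=0$ and $\dim H^1=[K:\Q_p]$. So $H^1(t^{-a}\cR(\eta))$ surjects onto $H^1(t^{-a}\cR(\eta)/t^a\cR(\eta))$. For $a\gg0$ the latter group is $H^1(K,W_{\dR}(\cR(\eta)))$, where $W_{\dR}$ denotes the associated $B_{\dR}$-representation. By d\'evissage, every successive extension $\cD'$ of modules $\cR(\eta)[1/t]$ satisfies
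\begin{equation}\label{surj}
H^2(\cD')=0,\qquad H^1(\cD')\twoheadrightarrow H^1(K,W_{\dR}(\cD')).
\end{equation}

Let $C\to C/J$ be a surjection of artinian local $E$-algebras. Suppose given a triangulated deformation over $C/J$, and a lift to $C$ of its flagged $B_{\dR}$-representation. The weight map on characters is smooth, so we can lift each character to a $\delta_{C,i}$ with the prescribed weight. Suppose that the step $\cD_{C,i-1}$ of the triangulation has been constructed, and put $\cD'=J\cD_{C,i-1}(\delta_{C,i}^{-1})$. By \eqref{surj}, lifts of the next extension exist. They form a torsor under $H^1(\cD')$, and the lifts of its $B_{\dR}$-representation form a torsor under $H^1(K,W_{\dR}(\cD'))$. By \eqref{surj} again, some lift induces the prescribed one.

This description also shows that the groupoid of triangulated deformations is smooth of dimension $[K:\Q_p]\,n(n+1)/2$.

Step (c). By Berger's theory of $B$-pairs, deforming $D_{\rm rig}(r)$ amounts to deforming $\cD$ together with the lattice $B_{\dR}^+\otimes r$ \cite[\S3.5]{BHS3}. So (1) follows from Step (b) by base change. The scheme $X$ has the same dimension as the scheme of pairs ($\psi$, flags). Hence $\dim A_v=n^2+[K:\Q_p]\,n(n+1)/2$, which is the dimension of the trianguline variety.

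If $z_\nu\in\cE_\infty$, then $\widehat\co_{\cE_\infty,z_\nu}$ is a reduced equidimensional quotient of $A$ of the same dimension. It is therefore a union of components $A_{\nu'}$. On it, the Sen weights are the weights $(\nu+\varrho\pm\kappa)_{\tau,i}$ of the parameter. On $A_{\nu'}$ they are the $(\nu'+\varrho\pm\kappa)_{\tau,i}$, by \eqref{eig}. The $\kappa_{\tau,i}$ are distinct elements of the maximal ideal of $A_{\nu'}$, so $\nu'=\nu$.
\end{proof}

Let $\nu_0\in\Omega$ be the element with $\xi\in X^\circ_{\nu_0}$. Recall that $\psi$ is called \emph{regular} if it has a cyclic vector in each block.

\begin{lemma}\label{geom}
(1) The ring $A_{\nu_0}$ is regular. There is $d\in A$ which kills $\ker(A\to A_{\nu_0})$ and has image $c_{\nu_0}$ in $A_{\nu_0}$.

(2) Let $\alpha\in\Phi_z^+$, and let $\fp$ be a height one prime of $A_\nu$ that contains $\alpha^\vee$. If $\psi$ is regular at $\fp$, then $\fp$ also lies on $A_{s_\alpha\cdot\nu}$, and $\alpha^\vee$ is a uniformizer at $\fp$ on both components.

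(3) In (2), suppose that $\alpha$ is simple in $\Phi_z^+$ and that $\langle\nu+\varrho,\alpha^\vee\rangle<0$. Then $\psi$ is regular at $\fp$.
\end{lemma}
\begin{proof}
(1) Near $\xi$ we have $X_{\nu_0}=X^\circ_{\nu_0}$, which is smooth. It is cut out in $X$ by a minimal set $(u_i)$ of local equations of $O_{\nu_0}$. The universal element $\psi\in\fl$ defines a vector field on the space of flags and filtrations. This field is tangent to $O_{\nu_0}$, so $\psi u_i=\sum_ja_{ij}u_j$. It vanishes on $X$, so $\det(a_{ij})$ kills every $u_j$ on $X$. At a point of $X_{\nu_0}^\circ$, the matrix $(a_{ij})$ gives the action of $\psi$ on the conormal space of $O_{\nu_0}$. Its determinant is therefore $\pm c_{\nu_0}$.

(2) For regular $\psi$, stable filtrations correspond to factorizations of the characteristic polynomial. By \eqref{eig}, the regular locus of each $X_\nu$ is thus a section over the scheme of pairs (regular $\psi$, flags). That scheme is smooth over $\ft^*$, and the sections attached to $\nu$ and $s_\alpha\cdot\nu$ agree over $\alpha^\vee=0$.

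(3) By flatness, $\fp\cap\hS=(\alpha^\vee)$, and the image of $\fp$ in $X$ has codimension one. By \eqref{eig}, this image lies in $X_\nu^\circ$ or in $X^\circ_{s_\alpha\cdot\nu}$. The second case is impossible, since $\dim O_{s_\alpha\cdot\nu}=\dim O_\nu+1$. So the image is dense in the irreducible divisor $\alpha^\vee=0$ of $X_\nu^\circ$. This divisor contains regular elements, because the root space of $\alpha$ lies in $\fb\cap\fl_\nu$.
\end{proof}

\subsection{A functor on category $\co$}
Consider the vectors of $V_\infty$ that are killed by a power of $\fn$. On this space, the operators $\exp(-\log u)\,u$ define a second action of $N$, which commutes with $\fg$. Take the $N_0$-invariants for this action, and define $\pi_t$ on them by means of this action. Then $\pi_ty=(\operatorname{Ad}(t)y)\pi_t$ for $y\in\fg$. Let $\bV_\nu$ be the generalized $z_\nu$-eigenspace, and put $\bV=\bigoplus_{\nu\in\mu+\Z\Phi}\bV_\nu$. It is a $\fg$-module with a commuting action of $\widehat R_\infty$, where we translate $z$ to $z_\nu$ to act on $\bV_\nu$.

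We work with the finitely generated $\rU(\fg)\otimes\hS$-modules $Q=\bigoplus_{\nu\in\mu+\Z\Phi}Q_\nu$ on which $\fn$ is locally nilpotent, and such that $h\in\ft$ acts on $Q_\nu$ by $\nu(h)+h\in\hS$. The base changes $\Delta(\nu)$ and $\nabla(\nu)$ of $\Delta$ and $\nabla$ are examples. A bar denotes reduction modulo the maximal ideal of $\hS$. Put
\[
\sM_\infty(Q)=\Hom_E\big(\Hom_{\fg,\hS}(Q,\bV),E\big),\qquad \sM(Q)=\sM_\infty(Q)/\fa .
\]
These functors are right exact and $\hS$-linear. The module $M_\nu:=\sM_\infty(\Delta(\nu))$ is the completed stalk of $\cM_\infty$ at $z_\nu$. For $\nu\in\Omega$ it is an $A_\nu$-module, finite free over $\Lambda$, and possibly zero.

Both functors take a Verma flag of $Q$ to a filtration with the corresponding graded pieces. Indeed, the flag splits over $\Frac\hS$, and the modules $M_\nu$ and $M_\nu/\fa$ are $\hS$-torsion-free.

\begin{lemma}\label{bgg}
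A non-zero map $\overline\Delta(\nu)\to\overline\Delta(\nu')$ induces an injection $\sM(\overline\Delta(\nu))\to\sM(\overline\Delta(\nu'))$.
\end{lemma}
\begin{proof}
The map is given by some non-zero $y\in\rU(\overline\fn)$. By (P1), $\Pi_\infty[\fa]$ satisfies \eqref{inj}. Let $V_\fa$ be its space of locally analytic vectors. As in Lemma \ref{theta}, we have a map
\[
y:V_\fa^{N_0}[T_0=\chi_{\nu'}]\longrightarrow V_\fa^{N_0}[T_0=\chi_\nu],
\]
which commutes with $T^+$ up to the twist by $\nu-\nu'$. We must show that it is surjective on generalized eigenspaces.

Take for $G_0=\overline N_1T_0N_0$ an Iwahori subgroup. Then our map is a direct summand of copies of the differential operator $y$ on $\cC^{\la}(\overline N_1,E)$. The transpose of this operator is multiplication by $y$ on the distribution algebra. It is injective, because the distribution algebra of a uniform group is a domain, and it has closed image by coadmissibility \cite{ST}. So our map is surjective.

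For strictly dominant $t$, the source is a union of Banach spaces on which $\pi_t$ is compact \cite[\S4.2]{EmI}. Let $a=\chi_{\nu'}(t)$. By Riesz theory, a vector of the source is the sum of a generalized $a$-eigenvector and of a vector that is infinitely divisible by $\pi_t-a$. The corresponding generalized eigenspace of the target is finite dimensional, so it contains no non-zero infinitely divisible vector. Hence $y$ is surjective on generalized eigenspaces of $\pi_t$. We conclude by decomposing these spaces under $T^+$ and $R_\infty$.
\end{proof}

We recall the construction of the deformed antidominant projective.

\begin{lemma}\label{big}
There is a module $P$ with a Verma flag whose graded pieces are the $\Delta(\nu)$ for $\nu\in\Omega$, each occurring once. For $\nu\in\Omega$ there are maps $i_\nu:\Delta(\nu)\to P$ and $q_\nu:P\to\nabla(\nu)$ such that
\begin{enumerate}
\item[(1)] $\overline{i_\nu}$ is a composite of inclusions $\overline\Delta(\nu)\subset\overline\Delta(\lambda)\subset\overline P$;
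\item[(2)] $q_\nu$ is surjective;
\item[(3)] $q_\nu i_\nu\in c_\nu\hS\,\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\mu_0$ such that $\mu-\mu_0$ is integral and $\langle\mu_0+\varrho,\alpha^\vee\rangle=0$ for all $\alpha\in\Phi_z$. No $h_{\alpha,k}$ vanishes at $\mu_0$, so $\Delta(\mu_0)=\nabla(\mu_0)$. Tensor this module with the irreducible algebraic representation of extremal weight $\lambda-\mu_0$. Let $P$ be the direct summand that belongs to the central character of $\lambda$. The weights $\nu-\mu_0$ for $\nu\in\Omega$ are extremal, so $P$ has the stated flag. Since $P$ is self-dual, it also has a flag by the $\nabla(\nu)$.

Over any quotient of $\hS$, we have $\Ext^1(\Delta(\nu),\nabla(\nu'))=0$. Moreover $\Hom(\Delta(\nu),\nabla(\nu'))$ is zero for $\nu\ne\nu'$, and is free on $\theta$ for $\nu=\nu'$ (cf.\ \cite[\S3.3]{Hum}). So $\Hom(\Delta(\nu),P)$ is free of rank one, compatibly with base change. Let $i_\nu$ be a generator. By Verma's theorem the composite in (1) exists. It is non-zero, which gives (1). Let $q_\nu$ be the dual of $i_\nu$. Then (2) follows from (1) and Nakayama's lemma.

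Let $\alpha^\vee$ be a factor of $c_\nu$, and write $\nu'=s_\alpha\cdot\nu=\nu+k\alpha$. Modulo $\alpha^\vee$, the element $\Theta_{\alpha,k}$ defines a map $\Delta(\nu)\to\Delta(\nu')$. Its composite with $i_{\nu'}$ has non-zero reduction, so it is a unit multiple of $i_\nu$ modulo $\alpha^\vee$. As $q_\nu i_{\nu'}=0$, we see that $\alpha^\vee$ divides $q_\nu i_\nu$. The factors of $c_\nu$ are pairwise coprime, so (3) follows.
\end{proof}

Put $M_P=\sM_\infty(P)$. It is finite free over $\Lambda$, and it embeds in $\bigoplus_\nu M_\nu\otimes\Frac\hS$. Hence it is an $A$-module. By Lemmas \ref{bgg} and \ref{big}(1), the map $i_\nu:M_\nu\to M_P$ is injective modulo the maximal ideal of $\Lambda$. Here we use that $M_\lambda$ is the first step of a filtration of $M_P$ with $\Lambda$-free graded pieces. Therefore
\begin{equation}\label{split}
i_\nu:M_\nu\to M_P\text{ is injective, with $\Lambda$-free cokernel.}
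\end{equation}

\subsection{Ranks at companion points}
If $A_\nu\ne0$, let $m_\nu\geq0$ be the rank of $M_\nu$ over the domain $A_\nu$. To compare these ranks, we attach two objects on $\cE_\infty$ to each pair $(\alpha,k)$.

The first is the coherent sheaf $\cL_{\alpha,k}$, the quotient of $\cM_\infty/h_{\alpha,k}$ by the sections $[\ell,\Theta_{\alpha,k}]$. Its fibers are dual to the spaces of eigenvectors killed by $h_{\alpha,k}$ and $\Theta_{\alpha,k}$.

For the second, let $\tau$ be the embedding to which $\alpha$ belongs, and let $v$ be its place. The $\tau$-component of $D^+_{\rm dif}(r_v)/t^{k+1}$ varies in a vector bundle, compatibly with base change (see \cite{BeCo,Fon}). On an affinoid, it is defined after a finite cyclotomic extension of scalars. Fontaine's connection induces a linear endomorphism $\partial$ of this bundle. Let $Y_{\alpha,k}$ be the closed analytic subset where $\partial$ has no cyclic vector. At a de Rham point of $\{h_{\alpha,k}=0\}$, the operator $\partial$ is semisimple and has a repeated eigenvalue. So such points lie in $Y_{\alpha,k}$.

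\begin{lemma}\label{length}
Let $\nu'\in\Omega$ and $\alpha\in\Phi_z^+$ satisfy $k=\langle\nu'+\varrho,\alpha^\vee\rangle>0$, and put $\nu=s_\alpha\cdot\nu'$. Let $\fp$ be a height one prime of $A_{\nu'}$ that contains $\alpha^\vee$. Then $\fp\notin Y_{\alpha,k}$ if and only if $\psi$ is regular at $\fp$. In that case $A_\nu\ne0$, and the completed stalk of $\cL_{\alpha,k}$ at $z_{\nu'}$ has length $m_{\nu'}-m_\nu$ at $\fp$.
\end{lemma}
\begin{proof}
Over $A$, the bundle is the direct sum of the $\Fil^a/\Fil^{a+k+1}$, over the blocks of $\tau$ and the indices $a$. On such a summand $\partial=-a\pm\psi$. Different summands have different eigenvalues. At $\fp$, the operator $\psi$ has exactly one repeated eigenvalue. By \eqref{eig}, its generalized eigenspace is a plane whose two jumps differ by $k$. So this plane occurs whole in exactly one summand. This proves the equivalence.

The element $\Theta_{\alpha,k}$ induces a map $M_\nu/\alpha^\vee\to M_{\nu'}/\alpha^\vee$, whose cokernel is the completed stalk of $\cL_{\alpha,k}$. Both modules are free over $\Lambda/\alpha^\vee$, so the map is injective by Lemma \ref{bgg}. By Lemma \ref{geom}(2), their lengths at $\fp$ are $m_\nu$ and $m_{\nu'}$.
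\end{proof}

\begin{proposition}\label{ranks}
The rank $m_\nu$ is the same positive integer $m$ for all $\nu\in\Omega$ with $A_\nu\neq0$.
\end{proposition}
\begin{proof}
For $\alpha\in\Phi^+$ consider the following assertion.
\begin{itemize}
\item[$(\ast_\alpha)$] Let $k\geq1$, and let $D$ be an irreducible component of $\{h_{\alpha,k}=0\}\subset\cE_\infty$. If $D$ contains a generic point and lies in the support of $\cL_{\alpha,k}$, then $D\subset Y_{\alpha,k}$.
\end{itemize}

Step (a). Suppose that $(\ast_\alpha)$ holds for the simple roots $\alpha$ of $\Phi_z^+$. We deduce the proposition at $z$. Let $\nu\neq\lambda$ with $A_\nu\ne0$. Choose such a root with $\langle\nu+\varrho,\alpha^\vee\rangle=-k<0$, and a height one prime $\fp$ of $A_\nu$ containing $\alpha^\vee$. By Lemma \ref{geom}, $\psi$ is regular at $\fp$, and $\fp$ lies on $A_{\nu'}$ for $\nu'=s_\alpha\cdot\nu$.

Suppose that $m_{\nu'}\ne m_\nu$. By Lemma \ref{length}, $z_{\nu'}\in\cE_\infty$, and $\fp$ is a branch of a component $D$ that lies in the support of $\cL_{\alpha,k}$ but not in $Y_{\alpha,k}$. This contradicts $(\ast_\alpha)$. So $m_\nu=m_{\nu'}$, and by iteration $m_\nu=m_\lambda$. This number is positive because $M_\mu\ne0$.

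Step (b). We first show that every component $D$ of $\{h_{\alpha,k}=0\}$ has a point of integral weight. By (P2), $D$ maps onto an irreducible component of a Fredholm hypersurface over the smooth divisor $\{h_{\alpha,k}=0\}\subset\cW_\infty$. By \cite[\S4]{Con}, such a component is again a Fredholm hypersurface. So the image of $D$ is Zariski-open in a connected component $C$ of that divisor. The map $\chi\mapsto d\chi$ on $\widehat T_0$ is an increasing union of finite \'etale covers of polydiscs. Hence $C$ maps onto the hyperplane $h_{\alpha,k}=0$ of $\ft^*$, and so has points of integral weight. Such points are Zariski-dense in a neighborhood of any one of them. So some of them lie in the image of $D$.

Around such a point, choose an irreducible affinoid piece $D_0\subset D$ that is finite and surjective over a small polydisc in $C$.

We now prove $(\ast_\alpha)$ for $\alpha$ simple in $\Phi^+$. Consider the points $y\in D_0$ whose weight $\mu_y$ is integral, and for which $k_\beta=\langle\mu_y+\varrho,\beta^\vee\rangle$ exceeds the bound of Lemma \ref{theta} for all simple $\beta\ne\alpha$. They are Zariski-dense in $D_0$. Since $y$ lies in the support of $\cL_{\alpha,k}$, it has a non-zero eigenvector killed by $X_{-\alpha}^k$. By Lemma \ref{theta}, this vector is also killed by the $X_{-\beta}^{k_\beta}$. It therefore generates a finite dimensional $\fg$-module, and is locally algebraic. By (P3), $y$ is de Rham. Hence $D\subset Y_{\alpha,k}$.

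By Step (a), the proposition holds at every generic point of $\cE_\infty$ of integral weight.

Step (c). We prove $(\ast_\alpha)$ for arbitrary $\alpha$. We claim that the non-generic points of $D_0$ lie in a proper closed subset. The failure of (ii) is a closed condition, and it does not hold on all of $D$. Suppose that (i) fails for $(v,i,j)$. Then the sum of the weights of $\delta_{v,i}/\delta_{v,j}$ is an integer. This integer is bounded on $D_0$, because the valuation of $(\delta_{v,i}/\delta_{v,j})(p)$ is bounded. The sum of the weights is non-constant on $D_0$, unless $F_v^+=\Q_p$ and $\pm\alpha$ is the root $(v,i,j)$. In that case the failure of (i) for $(v,i,j)$ is itself a closed condition on $D$, and it does not hold on all of $D$. This proves the claim.

It follows that $D$ contains a generic point $z'$ of integral weight. Suppose that $D\not\subset Y_{\alpha,k}$, and apply Lemma \ref{length} to a branch of $D$ at $z'$. The proposition holds at $z'$, so $\cL_{\alpha,k}$ has length zero along this branch. This contradicts the assumption on $D$. So $(\ast_\alpha)$ holds, and Step (a) completes the proof.
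\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{s45}
\begin{proposition}\label{free}
The $A$-module $M_P$ is free of rank $m$.
\end{proposition}
\begin{proof}
Write $A_0=A_{\nu_0}$ and $c=c_{\nu_0}$. The module $M_{\nu_0}$ is maximal Cohen--Macaulay over the regular ring $A_0$, so $M_{\nu_0}\cong A_0^m$. Multiplication by the element $d$ of Lemma \ref{geom}(1) defines a map $M_{\nu_0}\cong A_0^m\to A^m$. By \eqref{split}, the module $M_P/i_{\nu_0}M_{\nu_0}$ is maximal Cohen--Macaulay or zero. Since $A$ is Gorenstein, we have $\Ext^1_A(M_P/i_{\nu_0}M_{\nu_0},A)=0$. So our map extends to
\[
\varphi:M_P\longrightarrow A^m .
\]
Let $\varphi_0:M_P\to A_0^m$ be its reduction. By construction, $\varphi_0(i_{\nu_0}M_{\nu_0})=cA_0^m$.

The map $q_{\nu_0}:M_P\to\sM_\infty(\nabla(\nu_0))$ is surjective. Over $\Frac\hS$ it is the projection onto the part supported on $A_0$. As $A_0$ is $\hS$-torsion-free, $\varphi_0$ factors through $q_{\nu_0}$. Lemma \ref{big}(3) now gives
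\[
cA_0^m=\varphi_0(i_{\nu_0}M_{\nu_0})\subset c\,\varphi_0(M_P).
\]
Hence $\varphi_0$ is surjective, and so is $\varphi$ by Nakayama's lemma. By Proposition \ref{ranks}, $M_P$ has rank $m$ at every minimal prime of the reduced ring $A$. So $\ker\varphi$ vanishes at these primes. The module $M_P$ is maximal Cohen--Macaulay and has no other associated primes. Thus $\ker\varphi=0$.
\end{proof}

Now let $z\in\cE$, so that $\fa$ is generated by the augmentation ideal and $\sM(\Delta(\nu))=\widehat\cM_{z_\nu}$. Put $\bT=A/\fa$. By Proposition \ref{free}, $A$ is finite free over $\Lambda$. So $\bT$ is Gorenstein and finite free over $\hS$, and $\sM(P)=\bT^m$.

The decomposition $\sM(P)\otimes\Frac\hS=\bigoplus_\nu\widehat\cM_{z_\nu}\otimes\Frac\hS$ is given by idempotents of $\bT\otimes\Frac\hS$, because the components $A_\nu$ are disjoint over $\Frac\hS$. Hence $\widehat\co_{\cE,z_\nu}$ is the image of $\bT$ in the $\nu$-th factor. We again write $J_\nu$ for the kernel of $\bT\to\widehat\co_{\cE,z_\nu}$.

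The functionals $\phi\mapsto\ell(\phi(y))$, for $\ell\in V^\vee$ and $y\in\nabla$, have no common kernel on $\Hom(\nabla(\mu),\bV[\fa])$. So they generate $\sM(\nabla(\mu))$. Their images in $\sM(\nabla(\mu))\otimes\Frac\hS=\widehat\cM_z\otimes\Frac\hS$ are the $[\ell,y]$. Thus $\widehat\cN_z$ is the torsion-free quotient of $\sM(\nabla(\mu))$. Since $q_\mu$ is surjective, it induces an isomorphism
\[
(\bT/J_\mu)^m\xrightarrow{\ \sim\ }\widehat\cN_z .
\]
So $\cN$ is free of rank $m$ near $z$. The same argument applies at each companion point, which gives (3).

Order the Verma flag of $P$ so that the $\Delta(\nu)$ with $\nu\not\le\mu$ come first. Let $P_{\le\mu}$ be the quotient of $P$ by these terms. We have an exact sequence
\[
0\to\Delta(\mu)\to P_{\le\mu}\to P_{<\mu}\to0,
\]
which stays exact under $\sM$. The map $q_\mu$ factors through $P_{\le\mu}$. It is surjective in weight $\mu$, so its restriction to $\Delta(\mu)$ is a unit multiple of $\theta$.

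The module $\sM(P_{<\mu})$ is an $\hS$-torsion-free quotient of $\bT^m$. It therefore equals $(\bT/J)^m$, where $J=\bigcap_{\nu<\mu}J_\nu$. So $\widehat\cM_z$ is the image of $J^{\oplus m}$ in $\sM(P_{\le\mu})$. Applying $q_\mu$, we obtain $\widehat\cM_z=J\widehat\cN_z$. Since $\widehat\cN_z$ is free, $\widehat\cI_z$ is the image of $J$. This proves (1) and the first part of (2).

Finally, by \eqref{split}, $i_\mu$ identifies $\widehat\cM_z$ with an $\hS$-saturated submodule of $\bT^m$ that spans the $\mu$-th factor over $\Frac\hS$. Hence $\widehat\cM_z\cong\omega^{\oplus m}$, where $\omega=\Hom_\bT(\bT/J_\mu,\bT)$ is the canonical module of $\bT/J_\mu$. We also have $\widehat\cM_z\cong\widehat\cI_z^{\oplus m}$. So $\widehat\cI_z\cong\omega$ by the Krull--Schmidt theorem. \qed

\section{Two-variable $p$-adic $L$-functions}\label{s5}
We return to the setting and the normalizations of \cite{Ding}. Thus $G=\GL_2(\Q_p)$ and $\Pi=\widetilde H^1_c(K^p,E)_{\overline\rho}$, with $\overline\rho$ absolutely irreducible. No Taylor--Wiles hypothesis is needed in this section. The eigencurve $\cC$ is defined by the invariants of $J_B(V)$ under $T_1=\operatorname{diag}(\Z_p^\times,1)$, and it lies over the space $\cW$ of characters of $\Z_p^\times$. The element $h=\operatorname{diag}(1,-1)\in\ft$ is an \'etale coordinate on $\cW$. So \S\ref{s3} applies to $\cC$ without change.

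\begin{proposition}\label{curve}
Let $z\in\cC$. If $h(z)\notin\Z_{\ge0}$, then $\cN_z=\cM_z$. Suppose that $h(z)=k\in\Z_{\ge0}$. Let $J_z$ be the generalized $z$-eigenspace of $J_B(V)^{T_1}[h=k]$, and $J_z^{\rm cl}$ its subspace of classical vectors. Then $\cN_z/\cM_z\cong(J_z/J_z^{\rm cl})^\vee$.
\end{proposition}
\begin{proof}
The first case follows from Lemma \ref{shap}. In the second case, the same lemma shows that multiplication by $h-k$ identifies $\cN_z/\cM_z$ with the submodule of $\cM_z/(h-k)=J_z^\vee$ generated by the $[\ell,X_-^{k+1}]$, where $X_-$ spans $\overline\fn$. This submodule is the annihilator of $\ker X_-^{k+1}=J_z^{\rm cl}$.
\end{proof}

Identify $N_0$ with $\Z_p$, and extend functions by zero. For any small $\cU\subset\cC$, the composite
\[
\cC^{\la}(\Z_p^\times,E)\widehat\otimes\,\cN(\cU)^\vee_b\hookrightarrow\rI(\cN(\cU)^\vee_b)\xrightarrow{\ \iota\ }\Pi\xrightarrow{\{\infty\}-\{0\}}E
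\]
defines an element $L\in\cN(\cU)\widehat\otimes\,\co(\cW)$. This is a two-variable $p$-adic $L$-function around an arbitrary point of $\cC$, and it involves no choice.

Now let $z$ be a critical refinement of a newform of level prime to $p$, with $K^p$ the corresponding tame level. By \cite[\S4.1]{Ding}, $\cC$ is smooth at $z$ and $\cM^\pm$ is free of rank one. Moreover $\dim J_z^\pm=e$ and $\dim J_z^{{\rm cl},\pm}=1$. Proposition \ref{curve} gives $\cN^\pm=r^{1-e}\cM^\pm$, where $r$ is a uniformizer at $z$. So Theorem \ref{adj} recovers \cite[Thm.~4.2]{Ding}, and Ding's function $L^\pm$ is the coordinate of $L$ along a basis of $\cN^\pm$.

\begin{theorem}\label{comp}
Let $\mathscr L^\pm$ be Bella\"iche's two-variable $p$-adic $L$-function. On a neighborhood $\cU$ of $z$ we have $L^\pm=a^\pm\mathscr L^\pm$, with $a^\pm\in\co(\cU)^\times$.
\end{theorem}
\begin{proof}
We recall the construction of \cite[\S4]{Bel}. There is an affinoid neighborhood of $z$ with ring $\bT=R[r]/(r^e-u)$, where $R$ is the ring of a disc in $\cW$ with parameter $u$. The corresponding direct summand $M^\pm$ of the module of overconvergent modular symbols over $R$ is free of rank one over $\bT$. Let $\phi$ be a generator, and put
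\[
\Psi=\sum_{i=0}^{e-1}r^i\phi\otimes r^{e-1-i}\in M^\pm\otimes_R\bT .
\]
Then $\mathscr L^\pm$ is the Mellin transform of $\Psi(\{\infty\}-\{0\})$. The element $\Psi$ generates the kernel of $r\otimes1-1\otimes r$. So every $\bT$-valued eigensymbol of sign $\pm$ with the tautological eigenvalues is a multiple of $\Psi$.

Trivialize $\cN^\pm$. For a divisor $D$ of degree zero on $\mathbb P^1(\Q)$ and $f\in\cC^{\la}(\Z_p,E)$, define $\Psi'(D)(f)\in\co(\cU)$ as the functional
\[
v\longmapsto\langle\iota(f\otimes v),D\rangle,\qquad v\in\co(\cU)^\vee_b .
\]
Here $\langle\,,\rangle$ evaluates a class on a path between cusps \cite[Prop.~4.2]{Em05}. This pairing is invariant under the simultaneous action of $\GL_2(\Q)^+$ on classes and on paths. On functions supported in $\Z_p$, the action in the principal series is the usual weight action. The partition of $\Z_p$ into the sets $a+p\Z_p$ turns the action of $T$ on $v$ into that of $U_p$. Since $\iota$ is Hecke-equivariant, $\Psi'$ is an eigensymbol of sign $\pm$ with the tautological eigenvalues. So after shrinking, $\Psi'=a^\pm\Psi$ with $a^\pm\in\bT$, and $L^\pm=a^\pm\mathscr L^\pm$.

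Suppose that $a^\pm(z)=0$, and let $v$ be evaluation at $z$. Then the classes $\iota(f\otimes v)$ pair to zero with every $D$. They form a $T_1$-stable space, and $T_1$ permutes the connected components of the tower of modular curves transitively. So these classes vanish on all paths between cusps, and are therefore zero. The functions $f\otimes v$ generate $\rI(Ev)$, so this contradicts Theorem \ref{adj}(2). Hence $a^\pm$ is a unit near $z$.
\end{proof}

\end{document}
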